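\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Nearly Optimal Bounds for Low-Error Connectivity and\\ Deterministic Spanning Forest Computation in Dynamic Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two nearly optimal space lower bounds for dynamic streams, in which an $n$-vertex multigraph is presented as polynomially many edge insertions and deletions:
\begin{itemize}
\item A one-pass algorithm must decide whether the graph is connected, with failure probability $\delta\le 1/3$. We show that the space complexity is $\tilde\Theta(n\cdot\min\{n,\sqrt{\log(1/\delta)}\})$ bits. In particular, deterministic algorithms need $\Omega(n^2/\log^2 n)$ bits. Finding a spanning forest is known to require $\Omega(n\cdot\min\{n,\log(1/\delta)\})$ bits, so the decision problem can be polynomially easier than the search problem.
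\item A deterministic algorithm must output a spanning forest after $p$ passes. We show that it needs $\tilde\Omega(n^{1+1/p})$ bits. With the algorithm of \cite{ACK21}, this shows that $\Theta(\log n/\log\log n)$ passes are necessary and sufficient in $n\cdot\mathrm{polylog}(n)$ space.
\end{itemize}
The lower bounds apply to all algorithms, linear or not. The upper bound in the first result is a new linear sketch. It also gives a public-coin distributed protocol for connected components with messages of $O(\log^3 n+\log^{3/2}n\sqrt{\log(1/\delta)})$ bits.
\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose the edges of an $n$-vertex graph arrive one at a time, and we want either to decide whether the graph is connected or to output a spanning forest. If edges are never deleted, one algorithm solves both problems: keep each edge that closes no cycle. It is deterministic, makes one pass, and uses $O(n\log n)$ bits. Neither tolerating error nor settling for the one-bit answer saves more than a constant factor \cite{SW15}.

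With deletions the standard solution is the randomized AGM sketch \cite{AGM12}, which decides connectivity by finding a spanning forest. Nelson and Yu \cite{NY19} showed that the sketch achieves failure probability $\delta$ with $O(n\log(n/\delta)\log^2n)$ bits, and that this is optimal for spanning forest when $\delta>2^{-n^{1-\epsilon}}$. Chao, Cen, Ma and Wang \cite{CCMW26} recently settled the remaining values of $\delta$. In particular, spanning forest needs $\Omega(n^2)$ bits once $\delta\le 2^{-n}$. These lower bounds decode the input from the edges that a one-pass algorithm outputs, and they leave two questions open. Is connectivity itself equally hard? And can a few more passes substitute for randomness?

For the first question, the best published lower bound we know of is the $\Omega(n\log n)$ bound for insertion-only streams, even for deterministic algorithms (see the discussion in \cite{SY25}). We determine the answer up to logarithmic factors.

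\paragraph{Our Contribution I.} Let $\ell=\log(1/\delta)$ exceed a large constant. Any one-pass algorithm that decides connectivity in dynamic streams with failure probability $\delta$ uses
\[
\Omega\left(\min\left\{\frac{n^2}{\log^2n},\ \frac{n\sqrt\ell}{\log^{5/2}\ell}\right\}\right)
\]
bits (Theorem~\ref{thm:conn}). Conversely, $O(n\log^3n+n\sqrt\ell\log^{3/2}n)$ bits suffice even to output the connected components (Theorem~\ref{thm:upper}), and $O(n^2\log n)$ bits suffice to store the graph. Thus at $\delta=2^{-n}$ connectivity takes $\tilde\Theta(n^{3/2})$ bits, whereas spanning forest takes $\Omega(n^2)$.

\bigskip

Our sketch also works in the distributed model, where each vertex sees its own edges and public randomness, and sends one message to a referee. The messages have $O(\log^3n+\sqrt\ell\log^{3/2}n)$ bits. This matches Yu's $\Omega(\log^3n)$ lower bound \cite{Yu21} for all $\ell\le\log^3n$. For $\ell\ge\log^9n$, Robinson and Tan \cite{RT26} proved a lower bound of $\Omega(\min\{n,\ell\}^{1/3})$. Nelson and Yu conjectured that spanning forest needs $\Omega(\log(n/\delta)\log^2n)$-bit messages. Our protocol shows that no such bound holds for connectivity.

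The second question was studied in query models by Assadi, Chakrabarty and Khanna \cite{ACK21}. They find a spanning forest deterministically in $O(r)$ rounds with $\tilde O(n^{1+1/r})$ OR queries, each asking whether a given set of pairs contains an edge. A counter answers such a query, so $O(r)$ passes and $\tilde O(n^{1+1/r})$ bits suffice in dynamic streams. They also proved that $r$ rounds require $\tilde\Omega(n^{1+1/r})$ OR queries. That lower bound does not cover linear queries, let alone general streaming algorithms, for which we know of no earlier bound above $\Omega(n\log n)$ even for two passes.

\paragraph{Our Contribution II.} Any deterministic $p$-pass algorithm for spanning forest in dynamic streams uses $\Omega(n^{1+1/p}/(p^4\log^2n))$ bits (Theorem~\ref{thm:forest}). Hence the deterministic pass complexity in $n\cdot\mathrm{polylog}(n)$ space is $\Theta(\log n/\log\log n)$. It also follows that $p$ rounds of linear queries with polynomially bounded integer coefficients require $\tilde\Omega(n^{1+1/p})$ queries.

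\bigskip

Throughout, a \emph{dynamic stream} has at most $n^C$ updates, for a fixed constant $C\ge23$. Each update inserts or deletes one copy of a vertex pair, and no multiplicity ever becomes negative. We write $w$ for the final vector of multiplicities and call $e$ an \emph{edge} if $w_e>0$. A deterministic algorithm has a state in $\{0,1\}^s$, an arbitrary transition function for each pass, and an output determined by the last state. A randomized algorithm is a distribution over these, and must fail with probability at most $\delta$ on each fixed stream. Logarithms and mutual information are in base two, $n$ is sufficiently large, and tildes hide powers of $\log n$.

As in \cite{AGM12,ACK21}, this model allows parallel edges, and our lower bounds use them. We leave open whether the same bounds hold when the graph must be simple at all times. We also leave open whether Contribution II holds for deciding connectivity, and the correct power of $\ell$ in the distributed model.

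Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:rewrite} develops a tool shared by the two lower bounds, which are proved in Sections~\ref{sec:conn} and~\ref{sec:forest}. The algorithms are in the appendix.

\section{Proof Overview}\label{sec:overview}

The reduction in \cite{NY19} has one player insert a graph and another delete part of it. No stream of this form can give a nearly quadratic lower bound for connectivity: Appendix~\ref{app:short} shows that $\tilde O(n^{9/5})$ bits suffice deterministically on streams with $O(n^2)$ updates. We instead insert polynomially many random \emph{batches} of edges, and then replace some batches by others that lead to the same memory states.

\subsection{Connectivity lower bound}

We look for two streams that reach the same state and whose multiplicity vectors differ by a vector $D$ that is nonpositive, and not identically zero, on some cut. Deleting the coordinatewise minimum then empties the cut in exactly one of them.

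Consider first a real linear sketch, and let $\Gamma$ be the projection onto its row space. For random vertex signs $\chi$, put $y_{uv}=\chi_u\chi_v$. If the diagonal of $\Gamma$ is small, then every entry of $\Gamma y$ is small. So $D=y-\Gamma y$ lies in the kernel and is negative exactly on the cut defined by $\chi$.

A general algorithm has no kernel. However, we can resample each batch conditioned on the states before and after it. The difference $D^i$ between the two versions of batch $i$ has covariance $(I-\Gamma)/2$ for a positive semidefinite $\Gamma$. The diagonal of $\Gamma$ is small after we freeze the few pairs that the algorithm watches closely. If we orient each $D^i$ with a slight bias towards $y$, the sum drifts in the direction $y-\Gamma y$. On $q$ vertices the bias costs $O(q^2\log q)$ in relative entropy, so unbiased orientations work with probability $q^{-O(q^2)}$. The argument applies whenever the algorithm stores fewer than about $q$ bits per vertex, and this gives the square root.

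Earlier reductions from streaming algorithms to linear sketches \cite{Gan08,LNW14,AHLW16} need streams of more than polynomial length, and such reductions can fail on restricted streams \cite{KP20}. The idea of extracting linear structure from many players who each add a vector is due to Hosseini, Lovett and Yaroslavtsev \cite{HLY19}, who treat modular updates. We extract only a covariance matrix. Our freezing step is an entropy version of the density-restoring step in lifting theorems \cite{GPW17}.

\subsection{Spanning forest lower bound}

The stream consists of one group of batches for each pass, followed by a fixed ending. We maintain that almost all frozen pairs have final multiplicity zero, and that all other pairs have roughly the same large multiplicity. When pass $t+1$ forces us to freeze new pairs, we erase them by rewriting group $t$ in a way that passes $1,\dots,t$ cannot notice. Group $t$ comes \emph{after} group $t+1$ in the stream, so this rewriting does not change which pairs had to be frozen.

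We cannot erase everything, since the algorithm may know the total multiplicity of a set of pairs. But if it has only $\gamma$ bits of information per pair, we can move that multiplicity onto a random $\tilde O(\gamma)$ fraction of the set, much as in leverage score sampling \cite{SS11}. Letting $\gamma$ grow by a factor $\tilde O(s/n)$ per pass keeps the number of surviving frozen edges below $n/4$. The same geometric growth appears in the lower bound of \cite{ACK21} for finding one nonzero coordinate with linear queries.

\subsection{The connectivity sketch}

Run the AGM algorithm with its usual $O(\log^3n)$ bits per vertex. Except with probability $2n^{-k}$, it uses fewer than $k$ false edges and leaves fewer than $k$ trees unfinished. This yields $n^{O(k)}$ candidates for the components, and it remains to test whether any edge leaves a candidate.

A test counts edges between two random vertex sets of density about $1/\sqrt k$. We can run $\tilde O(k)$ tests while each vertex takes part in only $\tilde O(\sqrt k)$. Because multiplicities are nonnegative, a test detects a whole star of crossing edges without identifying any of them. Holm and Lolck \cite{HL26} also use edge counts to certify connections without finding edges. They reduce the deterministic message length from $n/2$ to $n/3+O(\log n)$.

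\section{Rewriting a Stream}\label{sec:rewrite}

Fix $\gamma>0$ and a set $Q$ of $q$ vertices, where $q$ is sufficiently large. Let $E$ be the set of pairs in $Q$, and put
\[
N=|E|<q^2/2,\qquad P=q^{20},\qquad \Delta=q^{12}.
\]
A \emph{random batch} goes through a fixed list of pairs that includes $E$, and inserts each independently with probability $1/2$. Its vector $X\in\{0,1\}^E$ records the insertions in $E$. We write $X_T$ for the restriction of $X$ to $T$.

Let a deterministic automaton start in state $S_0$ and read $P$ independent random batches with vectors $X^1,\dots,X^P$. Let $S_i$ be its state after batch $i$. A batch is \emph{equivalent} to batch $i$ if it also takes $S_{i-1}$ to $S_i$. A \emph{rewriting} replaces some batches by equivalent ones. Its \emph{effect} is the resulting change in $\sum_iX^i$.

\subsection{Frozen pairs}

Let $I_\sigma$ denote mutual information when one random batch is read from state $\sigma$, leading to state $S$. Put $h_\sigma(T)=I_\sigma(S;X\mid X_T)$. By the chain rule,
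\[
h_\sigma(T)-h_\sigma(T\cup U)=I_\sigma(S;X_U\mid X_T)\ge0.
\]
For a set $Z\subseteq E$ of \emph{frozen} pairs, let $T_i=T_i(Z)$ minimize $h_{S_{i-1}}(T)+\gamma|T\setminus Z|$ over $Z\subseteq T\subseteq E$, with ties broken by a fixed rule. Comparing $T_i$ with $T_i\cup U$ gives
\begin{equation}\label{eq:info}
I_{S_{i-1}}(S;X_U\mid X_{T_i})\le\gamma|U|\qquad\text{for all }U\subseteq E.
\end{equation}

\begin{definition}
The set $Z$ is \emph{stable} for the states $S_0,\dots,S_P$ if every $e\in E\setminus Z$ lies outside $T_i(Z)$ for at least $P/2$ indices $i$.
\end{definition}

\begin{lemma}\label{lem:stable}
Let $H=\frac1P\sum_ih_{S_{i-1}}(\emptyset)$. Every $Z_0\subseteq E$ is contained in a stable set $Z$ with $|Z\setminus Z_0|\le2H/\gamma$.
\end{lemma}
\begin{proof}
Let $\Phi(Z)$ be the average over $i$ of the minimum that defines $T_i(Z)$. Taking $T=Z$ shows that $0\le\Phi(Z)\le H$. Suppose $e\notin Z$ lies in $T_i(Z)$ for more than $P/2$ indices. Use $T_i(Z)\cup\{e\}$ as a candidate in the minimization for $Z\cup\{e\}$. The first term does not increase. The second term drops by $\gamma$ if $e\in T_i(Z)$ and is otherwise unchanged. Hence adding $e$ to $Z$ lowers $\Phi$ by more than $\gamma/2$. Starting from $Z_0$, this can happen at most $2H/\gamma$ times.
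\end{proof}

\subsection{Twin batches}

For every $Z$ and $i$, sample a \emph{twin} of batch $i$ using fresh randomness. The twin is a random batch conditioned on being equivalent to batch $i$ and agreeing with it on $T_i(Z)$. Let $D^i\in\{-1,0,1\}^E$ be the twin's vector minus $X^i$. We suppress its dependence on $Z$.

\begin{lemma}\label{lem:cov}
Fix $Z$, and condition on the first $i-1$ batches and their twins. Then $\E D^i=0$ and $\E[D^i(D^i)^\top]=\frac12(\Theta^i-\Gamma^i)$. Here $\Theta^i$ is the diagonal indicator matrix of $E\setminus T_i$. The matrix $\Gamma^i$ depends only on $S_{i-1}$ and $Z$, vanishes on the rows and columns in $T_i$, and satisfies
\begin{equation}\label{eq:gamma}
\max_f|\Gamma^i_{ef}|\le2\gamma\quad\text{and}\quad\sum_f(\Gamma^i_{ef})^2\le2\gamma\qquad\text{for all }e.
\end{equation}
\end{lemma}
\begin{proof}
Since $D^i$ vanishes on $T_i$, we work on the coordinates $E\setminus T_i$. Let $\xi=2X^i-\mathbf 1$, $\mu=\E[\xi\mid S_i,X^i_{T_i}]$ and $\Gamma^i=\E[\mu\mu^\top]$. Given $S_i$ and $X^i_{T_i}$, the batch and its twin are independent and identically distributed. As $\E[\xi\xi^\top]=I$, the formulas for the mean and covariance follow, and so does $0\preceq\Gamma^i\preceq I$.

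The bit $X^i_e$ is uniform and independent of $X^i_{T_i}$. By Pinsker's inequality and \eqref{eq:info},
\[
\Gamma^i_{ee}=\E\mu_e^2\le2I_{S_{i-1}}(S;X_e\mid X_{T_i})\le2\gamma.
\]
Positive semidefiniteness now gives the first bound in \eqref{eq:gamma}, and $(\Gamma^i)^2\preceq\Gamma^i$ gives the second.
\end{proof}

Let $\Theta$ and $\Gamma$ be the averages of $\Theta^i$ and $\Gamma^i$ over $i$. They depend only on $Z$ and the states, and they vanish on the rows and columns in $Z$. By convexity, $\Gamma$ satisfies \eqref{eq:gamma}. If $Z$ is stable, then $\Theta_{ee}\in[1/2,1]$ for all $e\notin Z$.

For $e\in J\subseteq E$, call batch $i$ \emph{$(J,e)$-lowerable} if it inserts $e$ and some equivalent batch omits $e$ while agreeing with it on $J\setminus\{e\}$. Let $\pi_i(J,e)$ be the probability of this event given $S_{i-1}$.

\begin{lemma}\label{lem:typical}
With probability at least $1-\exp(-q^4/10)$, the following hold for all $Z$, $J$ and $e\in J$:
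\begin{enumerate}
\item[(a)] every entry of $\sum_iD^i$ has absolute value at most $\Delta$;
\item[(b)] every entry of $\sum_iD^i(D^i)^\top-\frac P2(\Theta-\Gamma)$ has absolute value at most $\Delta$;
\item[(c)] at least $\sum_i\pi_i(J,e)-\Delta$ batches are $(J,e)$-lowerable.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $3N^22^N$ conditions. Each concerns a martingale with $P$ increments of absolute value at most $2$. By Azuma's inequality, each fails with probability at most $2\exp(-\Delta^2/8P)=2\exp(-q^4/8)$.
\end{proof}

We call the batches and their twins \emph{typical} when (a)--(c) hold.

\section{Connectivity Lower Bound}\label{sec:conn}

\begin{theorem}\label{thm:conn}
There is a constant $q_0$ such that the following holds for $q_0\le q\le n$. Any one-pass algorithm that decides connectivity in dynamic streams with failure probability $\delta\le q^{-2100q^2}$ uses $\Omega(nq/\log^2q)$ bits.
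\end{theorem}

The largest admissible $q$ is either $n$ or $\Theta(\sqrt{\ell/\log\ell})$, which gives the lower bound in Contribution I.

\begin{proof}
Put $b=\lfloor n/q\rfloor$, $r=4\log q$ and $\gamma=1/(128r^2)$. We derive a contradiction from the assumption that the algorithm uses $s\le\gamma bq^2/32$ bits.

\paragraph{Hard streams.} Fix $b$ disjoint blocks of $q$ vertices. A random batch inserts each pair that lies within a block with probability $1/2$. Independently sample $P$ batches, the algorithm's randomness $\omega$, and a uniformly random block $Q$. We apply Section~\ref{sec:rewrite} to $Q$ and to the automaton given by $\omega$.

An \emph{ending} is specified by a set $\emptyset\ne A\subsetneq Q$ and a vector $Y\in\{0,\dots,P\}^E$. It deletes $Y_e$ copies of each $e\in E$. It then inserts a path through $A$ and a path through all the vertices outside $A$. It is legal if $Y\le\sum_iX^i$. The final graph is connected exactly when an edge remains between $A$ and $Q\setminus A$.

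Call a sequence of batches \emph{bad} if, given $\omega$ and $Q$, the algorithm errs on it for some legal ending. A union bound over the endings gives
\begin{equation}\label{eq:bad}
\Pr(\text{the batches are bad})\le\delta\cdot2^q(P+1)^N\le\delta q^{11q^2}.
\end{equation}

\paragraph{Choosing the cut.} The insertions in different blocks are independent. So for fixed $\omega$ and any state $\sigma$, the values of $h_\sigma(\emptyset)$ for the $b$ blocks sum to at most $s$. The states are independent of $Q$, and hence $\E H\le s/b$. Let $Z$ be the stable set given by Lemma~\ref{lem:stable} with $Z_0=\emptyset$. By Markov's inequality, with probability at least $1/2$ we have $|Z|\le4s/(b\gamma)\le q^2/8$.

For a uniform $\chi\in\{-1,1\}^Q$, let $y_{uv}=\chi_u\chi_v$ and $A=\{u:\chi_u=1\}$. By \eqref{eq:gamma}, $(\Gamma y)_e$ is a polynomial of degree two in $\chi$ with $L_2$ norm at most $\sqrt{2\gamma}=1/(8r)$. Hypercontractivity states that $\|f\|_r\le(r-1)\|f\|_2$ for every such polynomial \cite[Theorem 9.21]{OD14}. Thus $\Pr(|(\Gamma y)_e|>1/4)\le2^{-r}=q^{-4}$. We can therefore fix $\chi$ with
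\[
\|\Gamma y\|_\infty\le1/4\qquad\text{and}\qquad q/4\le|A|\le3q/4.
\]
We choose $Z$ and $\chi$ as functions of $\omega$, $Q$ and the states alone. From now on we use the twins associated with this $Z$.

For $e\notin Z$ we have $y_e\cdot\frac P2((\Theta-\Gamma)y)_e\in[P/8,5P/8]$. Since $N\Delta\le P/16$, Lemma~\ref{lem:typical}(b) implies
\begin{equation}\label{eq:drift}
\frac P{16}\le y_e\sum_iD^i_e\ip{D^i}y\le P\qquad\text{for all }e\notin Z.
\end{equation}
With probability at least $1/3$, both $|Z|\le q^2/8$ and \eqref{eq:drift} hold.

\paragraph{Orienting the twins.} Fix vectors $D^i$ satisfying \eqref{eq:drift}. Let $\eta$ be the probability, over uniform signs $\varepsilon_1,\dots,\varepsilon_P$, that
\begin{equation}\label{eq:signs}
y_e\sum_i\varepsilon_iD^i_e>0\qquad\text{for all }e\notin Z.
\end{equation}
To bound $\eta$, put $\lambda=\sqrt{2048\ln q/P}$ and consider independent signs with means $\lambda\ip{D^i}y$. These means lie in $[-1,1]$. The left side of \eqref{eq:signs} now has expectation at least $\lambda P/16$. By Hoeffding's inequality, it is nonpositive with probability at most $\exp(-\lambda^2P/512)=q^{-4}$. So the biased signs satisfy \eqref{eq:signs} with probability at least $1/2$.

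A sign with mean $a$ has relative entropy at most $a^2$ nats with respect to a uniform sign. Summing \eqref{eq:drift} over $e$ gives $\sum_i\ip{D^i}y^2\le NP$. By data processing,
\[
\tfrac12\ln(1/\eta)-\ln2\le\lambda^2NP\le1024q^2\ln q,
\]
and thus $\eta\ge q^{-2048q^2}/4$.

\paragraph{The algorithm errs.} Condition on $\omega$, $Q$ and the states. Then $Z$ and $y$ are fixed. The pairs consisting of a batch and its twin are independent, and each pair is exchangeable. This has two consequences. First, \eqref{eq:bad} also holds for the sequence of twins. Second, swapping each pair with probability $1/2$ preserves the distribution, while multiplying the $D^i$ by uniform signs. So with probability at least $\eta/3$, we have $|Z|\le q^2/8$ and $y_e\sum_iD^i_e>0$ for all $e\notin Z$.

Suppose this happens. There are at least $3q^2/16>|Z|$ pairs between $A$ and $Q\setminus A$, and they all have $y_e=-1$. The vector $\sum_iD^i$ vanishes on $Z$. It is therefore nonpositive on all these pairs and negative on at least one. Let $Y$ be the coordinatewise minimum of $\sum_iX^i$ and $\sum_i(X^i+D^i)$. The ending $(A,Y)$ is legal for both sequences. It produces a connected graph after the original batches and a disconnected graph after the twins.

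Both sequences reach the state $S_P$, so one of them is bad. Hence $q^{-2048q^2}/12\le2\delta q^{11q^2}$, contradicting the assumption on $\delta$.
\end{proof}

\section{Multi-Pass Spanning Forest Lower Bound}\label{sec:forest}

\begin{theorem}\label{thm:forest}
Any deterministic $p$-pass algorithm that outputs a spanning forest in dynamic streams uses $\Omega(n^{1+1/p}/(p^4\log^2n))$ bits.
\end{theorem}

The last state must be able to specify any of the $n^{n-2}$ trees, so the algorithm uses $s\ge n$ bits. This proves the theorem for $p>\log n$, and we assume $p\le\log n$ below. In this section $Q$ is the whole vertex set, so that
\[
q=n,\qquad P=n^{20},\qquad\Delta=n^{12},\qquad\text{and we put}\qquad W=n^{15}.
\]
The next lemma says that a rewriting can bring almost any set of unfrozen pairs to multiplicity exactly zero. We deduce the theorem from it in Section~\ref{sec:adversary} and prove it in Section~\ref{sec:erase}.

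\begin{lemma}\label{lem:erase}
There is $\kappa=O(p^2\log^2n)$, with $\kappa\ge1$, for which the following holds. Suppose that $1/n\le\gamma\le1$, the batches and twins are typical, and $Z$ is stable. Let $U\subseteq E\setminus Z$, and let $w$ be an integer vector with $W/2\le w_e\le2W$ on $U$. Then some rewriting has an effect $D$ such that
\begin{enumerate}
\item $D_e=0$ for $e\in Z$;
\item $|D_e|\le W/(2p)$ for $e\notin Z\cup U$;
\item $w_e+D_e\ge0$ for all $e\in U$, with equality for all but at most $\kappa\gamma|U|$ of them.
\end{enumerate}
\end{lemma}

\subsection{The adversary}\label{sec:adversary}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Put $m=ps$ and $\beta=8p\kappa m/n\ge2$. If $\beta>n^{1/p}/20$, the theorem follows. Assume otherwise, so that $m\le n^2$ and $\beta^p\le n/20$. For $1\le t\le p$, let $\gamma_t=16m\beta^{t-1}/N$. Then
\begin{equation}\label{eq:params}
\gamma_1\ge\frac1n,\qquad\sum_{t=1}^p\frac{2m}{\gamma_t}\le\frac N4,\qquad\kappa\gamma_p=\frac{2n\beta^p}{pN}\le\frac14.
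\end{equation}

\paragraph{The stream.} The stream consists of groups $\cG_p,\cG_{p-1},\dots,\cG_1$ of $P$ batches each, in this order, followed by an ending. For each pair, the ending either only inserts copies or only deletes copies. The stream is therefore legal whenever its final vector is nonnegative.

Let $\cA_t$ be the automaton that runs the transition functions of passes $1,\dots,t$ side by side. It has at most $2^m$ states. Since $p2^m\exp(-n^4/10)<1$, Lemma~\ref{lem:typical} lets us fix the groups with the following property. For every $t$ and \emph{every} starting state of $\cA_t$, the group $\cG_t$ has twins that make it typical with parameter $\gamma_t$.

Running the algorithm on a stream determines the states of passes $1,\dots,t$ at the batch boundaries of $\cG_t$. These form a state sequence of $\cA_t$, which we call the \emph{$t$-th trace}. For any trace, the quantity $H$ in Lemma~\ref{lem:stable} is at most $m$.

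\paragraph{The invariant.} For $t=1,\dots,p$ we construct a stream with final vector $w\ge0$ and a set $Z_t$ such that
\begin{enumerate}
\item[(i)] the groups $\cG_p,\dots,\cG_t$ have not been changed;
\item[(ii)] $Z_t$ is stable for the $t$-th trace with parameter $\gamma_t$, and $|Z_t|\le\sum_{j\le t}2m/\gamma_j$;
\item[(iii)] $w$ has at most $(t-1)n/(4p)$ nonzero entries in $Z_t$;
\item[(iv)] $|w_e-W|\le(t-1)W/(2p)$ for all $e\notin Z_t$.
\end{enumerate}
The first trace does not depend on the ending. Obtain $Z_1$ from Lemma~\ref{lem:stable}, and then fix the ending so that $w=0$ on $Z_1$ and $w=W$ elsewhere. This ending is never changed, and all our streams have at most $n^{23}$ updates.

Suppose the invariant holds for some $t<p$. Apply Lemma~\ref{lem:stable} to the $(t+1)$-st trace of the current stream. This gives a stable set $Z_{t+1}\supseteq Z_t$ such that $U=Z_{t+1}\setminus Z_t$ has size at most $2m/\gamma_{t+1}$. Now rewrite $\cG_t$ using Lemma~\ref{lem:erase}, with automaton $\cA_t$, stable set $Z_t$ and this $U$. At most $\kappa\gamma_t|U|\le2\kappa m/\beta=n/(4p)$ entries in $U$ remain nonzero. So (i), (iii) and (iv) hold for $t+1$.

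By induction on the pass number, the rewriting preserves the first and last states of passes $1,\dots,t$. It therefore also preserves the first state of pass $t+1$. Since $\cG_{t+1}$ precedes $\cG_t$, the $(t+1)$-st trace is unchanged, and (ii) holds as well.

\paragraph{The output is wrong.} For $t=p$, at least $3/4$ of all pairs are edges, by (ii), (iv) and \eqref{eq:params}. Some vertex then has at least $n/2$ neighbors, so the output forest $F$ has at least $n/2$ edges. Rewrite $\cG_p$ using Lemma~\ref{lem:erase} with $U=F\setminus Z_p$. The algorithm still outputs $F$. But the number of pairs in $F$ that are edges of the new graph is at most
\[
(p-1)\frac n{4p}+\kappa\gamma_pn<\frac n2,
\]
a contradiction.
\end{proof}

\subsection{Erasing edges}\label{sec:erase}

We first solve an approximate version of the problem over the reals.

\begin{lemma}\label{lem:real}
Let $0<\gamma\le1$, and let $M$ be an $E\times E$ matrix with $\max_f|M_{ef}|\le4\gamma$ and $\sum_fM_{ef}^2\le8\gamma$ for all $e$. Let $U'\subseteq E$, and suppose $W/2\le w_e\le2W$ on $U'$. Then there are a vector $u$ supported on $U'$ with $\|u\|_\infty\le3W/\gamma$ and a set $K'\subseteq U'$ of size $O(p^2\gamma|U'|\log^2n)$ such that $v=u-Mu$ satisfies
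\[
|v_e|\le\frac W{4p}\ \text{ outside }U',\qquad w_e+v_e\ge2\Delta\ \text{ on }U',\qquad w_e+v_e\le32\Delta\ \text{ on }U'\setminus K'.
\]
\end{lemma}
\begin{proof}
Put $\epsilon=1/(8p)$, $\rho=\min\{1,280\gamma\epsilon^{-2}\ln n\}$ and $W_j=W/4^j$. We build $u$ and $K'$ in steps, starting from $u=0$ and $K'=\emptyset$. Before step $j=0,1,\dots$ we maintain a decomposition $w+v=a+r$ on $U'$. Here $a\ge0$ is supported on $K'$, and $W_j/2\le r_e\le2W_j$. Initially $a=0$ and $r=w$.

In step $j$, let $c_e=r_e-W_{j+1}\in[0,2W_j]$ for $e\in U'$. Let $\zeta_e$ be independent bits with mean $\rho$. Set $u^j_e=c_e(\zeta_e/\rho-1)$ on $U'$, and $u^j_e=0$ elsewhere. If $\rho=1$ then $u^j=0$. Otherwise, each $(Mu^j)_e$ is a sum of independent terms of mean zero. The terms are bounded by $8\gamma W_j/\rho$ and have total variance at most $32\gamma W_j^2/\rho$. Bernstein's inequality gives
\[
\Pr\left(|(Mu^j)_e|>\epsilon W_j\right)\le2\exp\left(-\frac{\epsilon^2\rho}{70\gamma}\right)=2n^{-4}.
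\]
By a union bound and Markov's inequality, we can fix $\zeta$ with $\|Mu^j\|_\infty\le\epsilon W_j$ and $\sum_e\zeta_e\le2\rho|U'|$.

Add $u^j$ to $u$, add the support of $\zeta$ to $K'$, and add $c_e\zeta_e/\rho$ to $a_e$. The new value of $r_e$ is $W_{j+1}-(Mu^j)_e$. It is within $W_{j+1}/2$ of $W_{j+1}$, as required.

Stop at the first $j$ with $W_j<16\Delta$, which takes $O(\log n)$ steps. Then $W_j\ge4\Delta$, so $2\Delta\le r_e\le32\Delta$. Outside $U'$ we have $|v_e|\le\epsilon\sum_jW_j\le W/(4p)$. Finally, $\|u\|_\infty\le\sum_j2W_j/\rho\le3W/\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:erase}]
We set aside a few pairs of $U$, make the others small using the twins, and then remove their remaining copies one at a time.

\paragraph{Setting pairs aside.} For $K\subseteq U$, let
\[
g(K)=\frac1P\sum_iI_{S_{i-1}}(S;X_{U\setminus K}\mid X_{T_i}).
\]
By \eqref{eq:info}, $g(\emptyset)\le\gamma|U|$. Starting from $K=\emptyset$, repeatedly add a pair that lowers $g$ by at least $1/8$. This stops with $|K|\le8\gamma|U|$. Put $U'=U\setminus K$ and $J=Z\cup U'$.

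Fix $e\in U'$ and let $\iota_i=I_{S_{i-1}}(S;X_e\mid X_{T_i},X_{U'\setminus\{e\}})$. By the chain rule and the stopping condition, $\sum_i\iota_i<P/8$. If $e\notin T_i$, then $X_e$ has entropy $1-\iota_i$ given $S$, $X_{T_i}$ and $X_{U'\setminus\{e\}}$. So the values of these variables determine $X_e$ with probability at most $\iota_i$. When $X_e=1$ and they do not determine it, the batch is $(J,e)$-lowerable. Hence $\pi_i(J,e)\ge1/2-\iota_i$.

By stability, $\sum_i\pi_i(J,e)\ge P/4-P/8$. Lemma~\ref{lem:typical}(c) now shows that at least $P/8-\Delta$ batches are $(J,e)$-lowerable.

\paragraph{Approximate erasure.} Let $\Theta^+$ be obtained from $\Theta$ by inverting its nonzero entries. By stability and \eqref{eq:gamma}, Lemma~\ref{lem:real} applies to $M=\Gamma\Theta^+$ and $U'$. Let $u$, $v$ and $K'$ be as in that lemma, and put $z=2\Theta^+u$. Then
\[
\tfrac12(\Theta-\Gamma)z=v\qquad\text{and}\qquad\|z\|_1\le12NW/\gamma\le6n^{18}\le P/100.
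\]
Independently replace each batch $i$ by its twin with probability
\[
\frac1{100}+\frac{\ip{D^i}z}P\in\left[0,\frac1{50}\right].
\]
The expected effect is $\frac1{100}\sum_iD^i+\frac1P\sum_iD^i(D^i)^\top z$. By Lemma~\ref{lem:typical}(a) and (b), it is within $\Delta/50$ of $v$ in every coordinate. By Hoeffding's and Markov's inequalities, some outcome replaces at most $P/25$ batches and has an effect $D'$ with $\|D'-v\|_\infty\le2\Delta$. Fix this outcome. Then $D'$ vanishes on $Z$, and the integer vector $w+D'$ is nonnegative on $U'$ and at most $34\Delta$ on $U'\setminus K'$.

\paragraph{Exact erasure.} For each $e\in U'\setminus K'$ in turn, pick $w_e+D'_e$ batches that are $(J,e)$-lowerable and have not yet been replaced. Replace each by an equivalent batch that omits $e$ and agrees with it on $J\setminus\{e\}$. We never run out of batches, because $P/8-\Delta-P/25\ge34\Delta N$.

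Let $D$ be the total effect. It vanishes on $Z$. The vector $w+D$ vanishes on $U'\setminus K'$ and is nonnegative on $K'$. Outside $J$,
\[
|D_e|\le\frac W{4p}+2\Delta+34\Delta N\le\frac W{2p}.
\]
In particular $w+D\ge0$ on $K$. The nonzero entries of $w+D$ in $U$ lie in $K\cup K'$, which has size $O(p^2\gamma|U|\log^2n)$.
\end{proof}

\appendix
\section*{Appendix}

\section{A connectivity sketch for small failure probability}\label{app:upper}

\begin{theorem}\label{thm:upper}
For every $0<\delta\le1/3$ there is a randomized linear sketch from which the connected components can be recovered with probability at least $1-\delta$. It has $O(\log^3n+\log^{3/2}n\sqrt{\log(1/\delta)})$ bits for each vertex, and these bits depend only on the randomness and on the edges at that vertex.
\end{theorem}

We make no claim about running time. For a vertex set $A$, let $\partial A$ be the set of edges with exactly one endpoint in $A$, ignoring multiplicities. Call $A$ \emph{closed} if $\partial A=\emptyset$, and \emph{open} otherwise.

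A \emph{test} $\tau$ consists of disjoint vertex sets $L,R$ and weights $c_{uv}\in\{1,2\}$. It sends $c_{uv}w_{uv}$ units of flow from each $u\in L$ to each $v\in R$. Let $\tau(v)$ be the net flow out of $v$, an $O(\log n)$-bit integer that is stored only for $v\in L\cup R$. The sum $\tau(A)=\sum_{v\in A}\tau(v)$ is the net flow out of $A$, so it vanishes when $A$ is closed. A family of tests \emph{detects} $A$ if $\tau(A)\ne0$ for one of its tests.

\begin{lemma}\label{lem:tests}
For every integer $k\ge1$ there is a distribution over families of tests such that
\begin{enumerate}
\item every vertex lies in $L\cup R$ for $O(\sqrt k\log n)$ tests;
\item for every multigraph, every $A$ with $1\le|\partial A|<k$ is always detected;
\item for each fixed multigraph and open $A$, the probability that $A$ is not detected is at most $n^{-10k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d=\lceil\sqrt{8k}\rceil$, so that $8k\le d^2\le16k$, and let $\alpha=1/(10d)$. A random test independently puts each vertex in $L$ with probability $\alpha$ and in $R$ with probability $\alpha$. Its weights are independent and uniform.

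Call a simple graph $Y$ \emph{small} if it has maximum degree at most $d$ and has $\mu$ edges, where $1\le\mu\le k$. Let $K$ be its set of vertices of degree exactly $d$. Then $|K|\le2\mu/d\le d/4$, so at most $|K|^2/2\le\mu/4$ edges lie inside $K$. Write each of the other edges as $(u,v)$ with $v\notin K$. A test \emph{isolates} $Y$ at this edge if
\begin{itemize}
\item $u\in L$ and $v\in R$;
\item $L\cup R$ contains no vertex of $K\setminus\{u\}$ and no other edge of $Y$.
\end{itemize}
Given the first condition, the second fails with probability at most $2\alpha|K|+4\alpha d+4\alpha^2\mu<1/2$. These events are disjoint for different edges. So a random test isolates $Y$ with probability at least $(3\mu/4)\alpha^2/2\ge\mu/(4800k)$.

Sample $\lceil2\cdot10^5k\ln n\rceil$ independent tests. They all fail to isolate $Y$ with probability at most $n^{-40\mu}$, and there are at most $n^{2\mu}$ graphs with $\mu$ edges. By a union bound and a Chernoff bound, with probability at least $1/2$ every small graph is isolated by some test and property 1 holds. Our distribution is obtained by conditioning on this event.

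Let $A$ be open, and let $Y$ be a maximal subset of $\partial A$ with maximum degree at most $d$. Suppose first that $|Y|<k$. Then some test isolates $Y$, at an edge $(u,v)$. By maximality, every edge of $\partial A\setminus Y$ meets $K$. So every edge of $\partial A$ between $L$ and $R$ contains $u$. The flow on these edges leaves $u$, and hence all of it crosses the cut in the same direction. Thus $A$ is detected. This case includes property 2.

If $|Y|\ge k$, choose $k$ edges of $Y$. They form a small graph, so with probability at least $1/4800$ a random test has an edge of $\partial A$ between $L$ and $R$. Changing the weight of that edge changes $\tau(A)$. Hence $\tau(A)\ne0$ with probability at least $1/9600$. All tests miss $A$ with probability at most $n^{-20k}$, and the conditioning at most doubles this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $k=\max\{111,\lceil\log_n(3/\delta)\rceil\}$. The sketch has two independent parts. One is the family of Lemma~\ref{lem:tests}, which takes $O(\sqrt k\log^2n)$ bits per vertex. The other is the following version of the AGM sketch, which takes $O(\log^3n)$ bits per vertex.

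\paragraph{Growing a forest.} Orient every pair $e$ and give it a distinct identifier $\mathrm{id}(e)\le n^2$. There are $r=\lceil160\ln n\rceil$ rounds, each with levels $i=1,\dots,\lceil2\log n\rceil$. Independently for each round, level and pair $e$, sample $e$ with probability $2^{-i}$ and choose a uniform fingerprint $f(e)\in\{1,\dots,n^4\}$. For each round and level, a vertex stores the sum of
\[
\pm w_e\cdot(1,\mathrm{id}(e),f(e))
\]
over its sampled pairs, with signs given by the orientation.

The decoder starts with the empty forest $F$. In each round, for every tree $C$ and every level, it sums the stored triples over $C$ to get $(a_1,a_2,a_3)$. It \emph{reports} a pair $e$ leaving $C$ if $a_1\ne0$, $a_2=a_1\mathrm{id}(e)$ and $a_3=a_1f(e)$. It then adds the reported pairs to $F$, skipping those that close cycles.

\paragraph{Few reports are false.} Condition on everything except the fingerprints of non-edges, which appear in no stored sum. At most $n^2$ of these fingerprints are ever examined. Each is compared with at most two values, which are determined before its round begins. So the probability that at least $k$ non-edges are reported is at most $(n^2\cdot2n^{-4})^k\le n^{-k}$.

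\paragraph{Few trees stay open.} Suppose a round begins with $t$ open trees. An open tree $C$ \emph{succeeds} if some level samples exactly one edge of $\partial C$, in which case that edge is reported. The level with $2^{-i}|\partial C|\in(1/4,1/2]$ shows that $C$ succeeds with probability at least $3/16$. Let $t'$ be the number of successes.

Finner's inequality \cite{Fin92} states that $\E\prod_Cg_C\le\prod_C(\E g_C^2)^{1/2}$ for nonnegative functions $g_C$ of independent variables, provided each variable affects at most two of them. Each edge leaves at most two trees. Taking $g_C=2^{-1/2}$ on success and $g_C=1$ otherwise, we get
\[
\Pr(t'<t/16)\le2^{t/32}\,\E2^{-t'/2}\le2^{t/32}(29/32)^{t/2}\le\exp(-t/40).
\]
A successful tree merges with another open tree, and a union of closed sets is closed. So the number of open trees never increases, and it drops by at least $t'/2$. If at least $k$ open trees remain at the end, then at least $r/2$ rounds had $t\ge k$ and $t'<t/16$. This has probability at most $2^r\exp(-kr/80)\le n^{-k}$.

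\paragraph{Finding the components.} A \emph{candidate} is a vertex set obtained by deleting at most $k$ pairs from $F$ and taking the union of at most $3k$ of the resulting trees. There are at most $n^{5k}$ candidates, and they are independent of the tests. By Lemma~\ref{lem:tests}, every open candidate is detected except with probability $n^{-5k}$.

Suppose that $F$ has fewer than $k$ non-edges and fewer than $k$ open trees. A closed tree of $F$ that contains no non-edge is a component. Deleting the non-edges splits the other trees into at most $3k$ pieces in total, each connected in the graph. So every component is a candidate.

The decoder outputs the minimal nonempty candidates that are not detected. These are exactly the components, except with probability at most $3n^{-k}\le\delta$.
\end{proof}

\section{Deterministic connectivity on short streams}\label{app:short}

The following shows that a deterministic lower bound of $\tilde\Omega(n^2)$ requires streams of length $\tilde\Omega(n^{5/2})$.

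\begin{proposition}
On dynamic streams with at most $m$ updates, connectivity can be decided deterministically in one pass with $\tilde O(nm^{2/5})$ bits.
\end{proposition}
\begin{proof}
Let $t=\lceil nm^{2/5}\rceil$. Any list of $2t$ edges has a sublist of $t$ edges which, with weights doubled, preserves all cut values to within $2\sqrt{tn}$. To see this, pair up the edges, keep a random one from each pair, and apply Hoeffding's inequality to the $2^n$ cuts.

We summarize the insertions by repeated halving, as in \cite{MP80}. Buffer $i$ holds edges of weight $2^i$, and new edges enter buffer $0$. When buffer $i$ has $2t$ edges, we move such a sublist to buffer $i+1$ and discard the rest. This happens at most $m/(2^{i+1}t)$ times, with error at most $2^{i+1}\sqrt{tn}$ each time. We summarize the deletions separately in the same way. Using $\tilde O(t)$ bits, we can then estimate every final cut value to within an integer $a=O(m\sqrt{n/t}\log n)=\tilde O(m^{4/5})$.

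Also maintain one fixed family from Lemma~\ref{lem:tests} with $k=2a+1$, using $\tilde O(n\sqrt a)$ bits. A cut whose estimate exceeds $a$ is nonempty. Every other cut has at most $2a$ edges, so the tests decide whether it is empty.
\end{proof}

\end{document}
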